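\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsthm,amsmath,amssymb,amsfonts,hyperref}
\usepackage[shortlabels]{enumitem}
\usepackage[a4paper, total={6in, 8.6in}]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\LC}{\operatorname{LC}}
\newcommand{\supp}{\operatorname{supp}}
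\newcommand{\diag}{\operatorname{diag}}
\newcommand{\eps}{\varepsilon}

\title[Rigidity of twisted partial crossed products]{First $\ell^p$-cohomology and rigidity of twisted partial crossed products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a free minimal twisted action of a non-elementary hyperbolic group $G$ on the Cantor set, preserving a probability measure, we prove that the algebraic crossed product, as a complex $*$-algebra, determines the twisted transformation groupoid up to Kakutani equivalence. The comparison is with free actions of arbitrary countable groups, and the isomorphism is not assumed to preserve the diagonal. In particular, the algebra determines $G$ up to quasi-isometry, and it determines a free odometer up to virtual conjugacy. The same holds for all finitely generated non-amenable groups with non-zero first $\ell^p$-cohomology. The proof combines a Hochschild $1$-cocycle with values in Schatten classes and a polynomial estimate for products of commuting idempotents. A version for twisted partial actions is also obtained.
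\end{abstract}

\maketitle

\section{Introduction}

Crossed products turn dynamical systems into algebras. When the action is allowed to be partial and twisted \cite{DES}, \cite{Exel}, the construction covers Leavitt path algebras, twisted partial group algebras and many other Steinberg algebras. A basic problem is to decide how much of the dynamics can be read from the resulting algebra.

Homological invariants give part of the answer. Hochschild homology separates tensor products of Leavitt path algebras \cite{AC}, and for Steinberg algebras it is related to groupoid homology \cite{ACM}. M. Dokuchaev and E. Jerez \cite{DJ} constructed spectral sequences which converge to the Hochschild homology and cohomology of a twisted partial crossed product and start from the partial (co)homology of the group. Such invariants can tell algebras apart, but they do not give back the action.

The action, or rather its groupoid, can be recovered if one is also given the diagonal, that is, the subalgebra of functions on the underlying space. This was proved for $C^*$-algebras in \cite{Renault}, \cite{Li1} and for Steinberg algebras in \cite{ABHS}, \cite{Steinberg}, \cite{Twisted}. Thus the question is whether the diagonal is needed. For $*$-isomorphisms of integral Leavitt path algebras it is not \cite{Carlsen}, but the argument relies on the coefficient ring. Over $\CC$, unitary matrices move the diagonal in many ways. For $C^*$-algebras the diagonal is indispensable in general, already for actions of $\ZZ$ \cite{GPS} and for amenable actions of virtually free groups \cite[Remark A.7]{Suzuki}.

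For von Neumann algebras there is a strong positive result. S. Popa and S. Vaes \cite{PV1}, \cite{PV2} showed that the crossed product by a free ergodic probability measure preserving action of a non-elementary hyperbolic group has a unique Cartan subalgebra up to unitary conjugacy. Consequences for Cartan subalgebras of $C^*$-algebras are discussed in \cite{LR}, and recent progress for other groups and actions can be found in \cite{RecentA}, \cite{RecentB}. These theorems recover the orbit relation up to null sets. They do not recover the topological groupoid or the geometry of the group: for instance, non-abelian free groups of finite rank and closed hyperbolic surface groups are measure equivalent, but not quasi-isometric.

Our purpose is to prove a topological rigidity theorem for the algebraic crossed product. We write $\LC(X)$ for the algebra of locally constant complex functions on a space $X$, and $M_\infty(A)$ for the algebra of finitely supported $\NN\times\NN$ matrices over $A$.

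\begin{theoremA}
Let $G$ be a finitely generated non-amenable group with $H^1(G,\ell^qG)\neq0$ for some $1\le q<\infty$. Let $G$ act freely and minimally on the Cantor set $X$, preserving a probability measure. Let $H$ be any countable group acting freely on a totally disconnected compact metrizable space $Y$, and let $\sigma,\sigma'$ be locally constant unitary twists. If
\[
 M_\infty\bigl(\LC(X)\ast_\sigma G\bigr)\cong M_\infty\bigl(\LC(Y)\ast_{\sigma'}H\bigr)
\]
as complex $*$-algebras, then the two twisted transformation groupoids are Kakutani equivalent. In particular, $H$ is finitely generated and quasi-isometric to $G$. For trivial twists, conversely, Kakutani equivalence implies the existence of such an isomorphism.
\end{theoremA}

The hypothesis on $G$ is satisfied by all non-elementary hyperbolic groups \cite{Elek1}, \cite{Puls}. More generally, it holds for the finitely generated non-elementary relatively hyperbolic groups, by \cite{Gerasimov} and the Floyd boundary criterion of \cite{Puls}. It also holds for the finitely generated groups with positive first $\ell^2$-Betti number \cite{BV}. Every countably infinite group has a free minimal Cantor action with an invariant probability measure \cite{Elek2}.

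In Section~\ref{sec:orbit} we recall twisted partial crossed products and their orbit representations. In Section~\ref{sec:cocycle} we turn a class in first $\ell^q$-cohomology into a Hochschild $1$-cocycle with values in Schatten classes. It vanishes on the diagonal, so for the twists considered in \cite{DJ} it comes from the term $E_2^{1,0}$ of their cohomological spectral sequence. The use of derivations to locate a Cartan subalgebra goes back to \cite{Peterson} and \cite{OP}.

Section~\ref{sec:idempotents} is devoted to products of commuting idempotents. A product of exponentially many elements of length $n$ may have exponential length. Proposition~\ref{prop:poly} implies that, if the factors are commuting idempotents, then the length measured by an $\ell^{2q}$-cocycle is only $O(n^2)$.

In Section~\ref{sec:eigen} we use this estimate to average the cocycle over a second diagonal. The outcome, Proposition~\ref{prop:eigen}, is that the second diagonal has eigenvectors in the orbit representation of \emph{every} point of an open set. For untwisted actions of hyperbolic groups, the corresponding statement for almost every point follows from \cite{PV2}, but it is not sufficient here. Our proof does not use von Neumann algebras.

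In Section~\ref{sec:groupoid} we recover the groupoid and the twist from the transition probabilities between the two eigenbases. A similar use of matrix coefficients is familiar from the rigidity of uniform Roe algebras \cite{SW}, \cite{BBFKVW}. Section~\ref{sec:main} contains the main result, Theorem~\ref{thm:main}, which is stated for twisted partial actions, and its consequences.

The proof uses the involution and the field $\CC$ in an essential way. We do not settle the corresponding question for arbitrary ring isomorphisms, and we do not claim that the two diagonals are conjugate by a unitary of the algebra.

Throughout, groups are countable, and $X$ and $Y$ are non-empty totally disconnected compact metrizable spaces. The circle group $\TT$ has its usual topology. We denote by $\cS^r$ the Schatten class of exponent $r$, and by $\|\cdot\|_r$ both its norm and the norm of $\ell^r$.

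\section{Twisted partial actions and their orbit representations}\label{sec:orbit}

\begin{definition}\label{def:system}
A \textbf{twisted partial system} $\Theta=(G,X,\theta,\sigma)$ consists of a partial action of $G$ by homeomorphisms $\theta_g:X_{g^{-1}}\to X_g$ between clopen subsets of $X$, together with locally constant functions $\sigma_{g,h}:X_g\cap X_{gh}\to\TT$. We require that they form a unital twisted partial action of $G$ on $D=\LC(X)$ in the sense of \cite{DES}, \cite{DJ}.
\end{definition}

We write $gx$ for $\theta_g(x)$ and $1_g$ for the characteristic function of $X_g$. The system is \emph{global} if $X_g=X$ for all $g$. It is \emph{free} if $gx=x$ implies $g=1$, and \emph{minimal} if all orbits are dense. A measure is \emph{invariant} if it is preserved by all $\theta_g$. An invariant probability measure of a minimal system has full support.

The crossed product $A=D\ast_\Theta G$ consists of the finite sums $a=\sum_h a_hu_h$ with $a_h\in 1_hD$. It is a unital $*$-algebra, in which
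\[
 u_gu_h=\sigma_{g,h}u_{gh},\qquad
 u_g^*=\overline{\sigma_{g^{-1},g}}\,u_{g^{-1}},\qquad
 u_gdu_g^*=(1_{g^{-1}}d)\circ\theta_{g^{-1}}\quad(d\in D).
\]
Put $\supp a=\{h\in G: a_h\ne0\}$. Then $\supp ab\subseteq(\supp a)(\supp b)$ and $\supp a^*=(\supp a)^{-1}$.

The transformation groupoid is $\cG=\{(g,x):x\in X_{g^{-1}}\}$. Its twist is the topological groupoid $\Sigma=\TT\times\cG$ with the product
\[
 (\lambda',h,gx)(\lambda,g,x)=(\lambda'\lambda\,\sigma_{h,g}(hgx),hg,x).
\]
For a second system $\Theta'=(H,Y,\theta',\sigma')$ we shall write $D'$, $B$, $v_h$, $\cH$, $\Sigma'$ in place of $D$, $A$, $u_g$, $\cG$, $\Sigma$.

\begin{definition}
The systems $\Theta$ and $\Theta'$ are \textbf{Kakutani equivalent} if there are clopen sets $O\subseteq X$ and $K\subseteq Y$, meeting all orbits, and an isomorphism of topological groupoids $\cG|_O\to\cH|_K$ which lifts to a $\TT$-equivariant isomorphism of topological groupoids $\Sigma|_O\to\Sigma'|_K$.
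\end{definition}

For $x\in X$ let $G_x=\{g\in G: x\in X_{g^{-1}}\}$. The \emph{orbit representation} $\pi_x$ is the $*$-representation of $A$ on $\ell^2(G_x)$ whose matrix in the standard basis $(\xi_g)$ is
\begin{equation}\label{eq:matrix}
 \langle\pi_x(a)\xi_g,\xi_{hg}\rangle=a_h(hgx)\,\sigma_{h,g}(hgx),\qquad g,hg\in G_x.
\end{equation}
Observe that $\|a\|:=\sup_x\|\pi_x(a)\|$ is finite. If we extend $\pi_x(a)$ by zero to $\ell^2(G)$, then $x\mapsto\pi_x(a)\xi_g$ is locally constant for each $g$.

The diagonal of $M_\infty(A)$ is the algebra of compactly supported locally constant functions on $X\times\NN$. The corresponding groupoid is $\cG\times(\NN\times\NN)$, and the orbit representations are the amplifications of the $\pi_x$ to $\ell^2(G_x)\otimes\ell^2(\NN)$.

In the next lemma, $(\cA,\cD,Z)$ stands either for $(A,D,X)$, or for $M_\infty(A)$, its diagonal and $X\times\NN$. A non-zero vector $\xi$ in a representation of $\cA$ is an \emph{eigenvector of weight} $z\in Z$ if $d\xi=d(z)\xi$ for all $d\in\cD$. We let $\omega_z(a)$ be the value at $z$ of the component of $a$ in $\cD$. It is a locally constant function of $z$. Compact open subsets of $Z$ will be identified with projections of $\cD$.

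\begin{lemma}\label{lem:free}
Suppose that $\Theta$ is free.
\begin{enumerate}[(i)]
\item Each orbit representation of $\cA$ is irreducible, and has an orthonormal basis with one eigenvector for each point of an orbit in $Z$.
\item An irreducible $*$-representation of $\cA$ with an eigenvector of weight $z$ is unitarily equivalent to the orbit representation attached to $z$.
\item The algebra $A$ is simple if and only if $\Theta$ is minimal.
\end{enumerate}
\end{lemma}

\begin{proof}
The standard basis vectors have distinct weights. Hence an operator commuting with $\cA$ is diagonal, and \eqref{eq:matrix} shows that it is scalar. This gives (i).

Given $a\in\cA$ and $z\in Z$, freeness provides a compact open neighbourhood $e$ of $z$ such that
\begin{equation}\label{eq:excision}
 eae=\omega_z(a)e.
\end{equation}
Consequently, $\langle a\xi,\xi\rangle=\omega_z(a)$ for any unit eigenvector $\xi$ of weight $z$. Since a cyclic representation is determined by the state of its cyclic vector, we obtain (ii).

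A non-zero ideal of $A$ contains an element $a$ with $a_1\neq0$, and so, by \eqref{eq:excision}, a non-zero projection of $D$. If $\Theta$ is minimal, finitely many translates of this projection cover $X$, and the ideal is $A$. Conversely, the elements whose coefficients are supported in a given invariant open set form an ideal.
\end{proof}

\section{Hochschild cocycles with values in Schatten classes}\label{sec:cocycle}

For $f:G\to\RR$ and $h\in G$ put $\nabla_hf(g)=f(hg)-f(g)$. Notice that
\begin{equation}\label{eq:subadd}
 \|\nabla_{hk}f\|_r\le\|\nabla_hf\|_r+\|\nabla_kf\|_r,\qquad 1\le r<\infty.
\end{equation}
We say that $f$ has \emph{$\ell^q$-gradient} if $\nabla_hf\in\ell^q(G)$ for every $h$. Thus $H^1(G,\ell^qG)\ne0$ means that some such $f$ does not belong to $\ell^q(G)+\RR$.

\textbf{Notation.} From now on $1\le q<\infty$ and $p=10q$.

\begin{definition}\label{def:E}
A bounded function $f:G\to\RR$ with $\ell^q$-gradient is \textbf{essential} for $\Theta$ if there are a finite set $S\subseteq G$, a number $\kappa>0$ and a non-empty open set $U\subseteq X$ such that
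\begin{equation}\label{eq:E}
 \sum_{s\in S}\|\nabla_s(f+t)\|_{\ell^p(G_x\cap s^{-1}G_x)}\ge\kappa
\end{equation}
for all $x\in U$ and all real $t\in\ell^p(G)$. The system has \textbf{property (E)} if it admits an essential function for some $q$.
\end{definition}

Given a finite symmetric set $S\subseteq G$, make $G_x$ into a graph by joining $g$ to $sg$, for $s\in S$, whenever both lie in $G_x$. We say that the orbits are \emph{uniformly non-amenable} if there is $c>0$ such that at least $c|V|$ edges leave any finite subset $V$ of any $G_x$. In that case, applying this inequality to the level sets of $|t|^r$ and using H\"older's inequality, one gets the usual estimate
\begin{equation}\label{eq:poincare}
 \|t\|_{\ell^r(G_x)}\le C_r\sum_{s\in S}\|\nabla_st\|_{\ell^r(G_x\cap s^{-1}G_x)},\qquad t\in\ell^r(G_x),
\end{equation}
where $1\le r<\infty$ and $C_r$ does not depend on $x$.

\begin{lemma}\label{lem:criterion}
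Suppose that the orbits are uniformly non-amenable, and let $f$ be bounded with $\ell^q$-gradient. Let $\Gamma$ be the connected component of $1$ in $G_{x_0}$ for some $x_0\in X$. If $f|_\Gamma\notin\ell^p(\Gamma)+\RR$, then $f$ is essential.
\end{lemma}

\begin{proof}
Put $M=C_p(1+\sum_{s\in S}\|\nabla_sf\|_p)$. There is a finite connected set $V\subseteq\Gamma$ containing $1$ such that $\|f-c\|_{\ell^p(V)}>M+1$ for all $c\in\RR$. Indeed, otherwise the constants obtained along an exhaustion of $\Gamma$ would be bounded, and a limit point $c$ would satisfy $f-c\in\ell^p(\Gamma)$.

Take $U=\{x:V\subseteq G_x\}$ and $\kappa=|V|^{-2}$, and assume that \eqref{eq:E} fails for some $x\in U$ and $t$. Then $\|t\|_{\ell^p(G_x)}\le M$ by \eqref{eq:poincare}. Moreover, on $V$ the function $f+t$ differs from its value $c$ at $1$ by at most $|V|\kappa$. Hence $\|f-c\|_{\ell^p(V)}\le M+1$, a contradiction.
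\end{proof}

\begin{proposition}\label{prop:examples}
The system $\Theta$ has property (E) in each of the following cases.
\begin{enumerate}[(i)]
\item $\Theta$ is global, $G$ is finitely generated and non-amenable, and $H^1(G,\ell^qG)\ne0$.
\item $G$ is a free group of finite rank, $S$ consists of a basis and its inverses, and all vertices of all the graphs $G_x$ have degree at least three.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $S$ be a finite symmetric generating set. Choose $f\notin\ell^q(G)+\RR$ with $\ell^q$-gradient, and let $f_n$ be its truncation at the levels $\pm n$. By Lemma~\ref{lem:criterion} it is enough to see that some $f_n$ is not in $\ell^p(G)+\RR$. Suppose that $f_n-c_n\in\ell^p(G)$ for all $n$. For $\eps>0$ the function $(|f_n-c_n|-\eps)_+$ has finite support, and its gradients are dominated by those of $f$. Then \eqref{eq:poincare} gives
\[
 \|f_n-c_n\|_q\le C_q\sum_{s\in S}\|\nabla_sf\|_q.
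\]
Evaluating at $1$, we see that the $c_n$ are bounded. Fatou's lemma now yields $f\in\ell^q(G)+\RR$, a contradiction.

(ii) Each $G_x$ is a forest with all degrees at least three, so at least $|V|$ edges leave any finite set $V$. Pick an edge $\{1,s\}$ of some $G_{x_0}$, and let $f$ be the characteristic function of one of the two halves into which it cuts the Cayley tree. The gradients of $f$ have finite support, and $f$ takes each of the values $0$ and $1$ infinitely often on the component of $1$. Thus Lemma~\ref{lem:criterion} applies.
\end{proof}

Let $f$ be bounded with $\ell^q$-gradient, and let $P$ be the operator of multiplication by $f$ on $\ell^2(G)$, or on its subspace $\ell^2(G_x)$. Then $P$ commutes with $\pi_x(D)$, and $[P,\pi_x(u_h)]$ is a weighted partial permutation whose weights have moduli $|\nabla_hf(g)|$. It follows that
\[
 a\longmapsto\bigl([P,\pi_x(a)]\bigr)_{x\in X}
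\]
is a Hochschild $1$-cocycle of $A$ which vanishes on $D$ and has values in $\cS^q$. By dominated convergence, $x\mapsto[P,\pi_x(a)]$ is continuous in the norm of $\cS^p$. Furthermore, $x\mapsto\pi_x(b)$ is bounded and $*$-strongly continuous for $b\in A$. Hence
\begin{equation}\label{eq:cont}
 x\longmapsto\pi_x(b)[P,\pi_x(a)]\pi_x(b')\quad\text{is continuous in $\cS^p$, for all $a,b,b'\in A$.}
\end{equation}

The next estimate is where the invariant measure is used.

\begin{lemma}\label{lem:schatten}
Let $\mu$ be an invariant probability measure. There is a constant $C$, depending only on $q$ and $\|f\|_\infty$, with the following property. If $a\in A$ satisfies $\|a\|\le1$, and $\|\nabla_hf\|_{2q}\le\beta$ for all $h\in\supp a$, then
\[
 \Bigl(\int_X\|[P,\pi_x(a)]\|_p^p\,d\mu(x)\Bigr)^{1/p}\le C\beta^{1/5}.
\]
\end{lemma}

\begin{proof}
We may assume that $|f|\le1/2$. Using a dyadic partition of unity, choose a smooth function $\varphi$ supported in $\{1/2\le|r|\le2\}$ such that $\sum_{j\ge0}2^{-j}\varphi(2^jr)=r$ for $|r|\le1$. Let $T_j(x)$ be obtained from $\pi_x(a)$ by multiplying its $(g',g)$-entry by $\varphi(2^j(f(g')-f(g)))$. Then
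\[
 [P,\pi_x(a)]=\sum_{j\ge0}2^{-j}T_j(x).
\]
Writing $\varphi(r)=\int\widehat\varphi(s)e^{isr}\,ds$, we have
\[
 T_j(x)=\int\widehat\varphi(s)\,e^{is2^jP}\pi_x(a)e^{-is2^jP}\,ds,
\]
so that $\|T_j(x)\|\le\|\widehat\varphi\|_1$.

For each $h\in\supp a$ there are at most $(2^{j+1}\beta)^{2q}$ elements $g$ with $|\nabla_hf(g)|\ge2^{-j-1}$. Hence \eqref{eq:matrix} and the invariance of $\mu$ give
\[
 \int\|T_j(x)\|_2^2\,d\mu\le\|\varphi\|_\infty^2(2^{j+1}\beta)^{2q}\sum_h\int|a_h|^2\,d\mu\le\|\varphi\|_\infty^2(2^{j+1}\beta)^{2q}.
\]
In the last step we used that $\sum_h|a_h(x)|^2=\|\pi_x(a)^*\xi_1\|^2\le1$. Since $\|T\|_p^p\le\|T\|^{p-2}\|T\|_2^2$ and $2q/p=1/5$, the norm of $T_j$ in $L^p(\mu;\cS^p)$ is at most a constant times $(2^j\beta)^{1/5}$. It remains to multiply by $2^{-j}$ and sum over $j$.
\end{proof}

\section{Products of commuting idempotents}\label{sec:idempotents}

Let $\Gamma$ be a set, and let $e_1,\dots,e_N$ be commuting idempotent $\Gamma\times\Gamma$ matrices over a field, which are row and column finite. Call a pair $\gamma\to\gamma'$ a \emph{step} if $e_i(\gamma',\gamma)\ne0$ for some $i$. The following lemma says that a product of the $e_i$ can join two distant points only along many parallel routes. The passage from determinants to disjoint paths is the classical one of \cite{Lindstrom}.

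\begin{lemma}\label{lem:paths}
Let $a$ belong to the unital algebra generated by $e_1,\dots,e_N$, let $a(\gamma',\gamma)\ne0$, and let $k\ge1$. Then either $\gamma'$ is reached from $\gamma$ in fewer than $2k$ steps, or there are $0\le m\le N$ and $2^k$ paths
\[
 \gamma_0^\nu\to\gamma_1^\nu\to\dots\to\gamma_m^\nu,\qquad 1\le\nu\le2^k,
\]
with the following properties:
\begin{enumerate}[(i)]
\item for each $l$, the $2^k$ points $\gamma_l^\nu$ are distinct;
\item each $\gamma_0^\nu$ is reached from $\gamma$ in $k$ steps, and $\gamma'$ is reached from each $\gamma_m^\nu$ in $k$ steps.
\end{enumerate}
\end{lemma}

\begin{proof}
The algebra is spanned by the products $e_I=\prod_{i\in I}e_i$. Choose $I$ minimal with $e_I(\gamma',\gamma)\ne0$. If $|I|<2k$, we are in the first case.

Otherwise, split $I$ into $k$ disjoint pairs $\{i_l^0,i_l^1\}$ and $m$ remaining indices $j_1,\dots,j_m$. For $\alpha\in\{0,1\}^k$ let $a_\alpha=\prod_{l}e_{i_l^{\alpha_l}}$, and consider the $2^k\times2^k$ matrix
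\[
 W(\alpha',\alpha)=(a_{\alpha'}\,e_{j_m}\cdots e_{j_1}\,a_\alpha)(\gamma',\gamma).
\]
The product in brackets is $e_J$ for some $J\subseteq I$, and $J=I$ exactly when $\alpha'$ and $\alpha$ differ in every coordinate. By the minimality of $I$, the matrix $W$ is a non-zero multiple of a permutation matrix.

On the other hand, $W=L\,e_{j_m}\cdots e_{j_1}R$, where $L(\alpha',\delta)=a_{\alpha'}(\gamma',\delta)$ and $R(\delta,\alpha)=a_\alpha(\delta,\gamma)$. Expand $\det W\neq0$ by the Cauchy--Binet formula. We obtain subsets $\Gamma_0,\dots,\Gamma_m$ of $\Gamma$, each of size $2^k$, for which the minors $R[\Gamma_0]$, $e_{j_l}[\Gamma_l,\Gamma_{l-1}]$ and $L[\Gamma_m]$ are all non-zero. The first and the last minor give (ii). A non-zero term of the minor of $e_{j_l}$ gives a bijection $\Gamma_{l-1}\to\Gamma_l$ made of steps. Following these bijections, we get the desired paths.
\end{proof}

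\begin{proposition}\label{prop:poly}
Let $e_1,\dots,e_N\in A$ be commuting idempotents whose supports lie in a finite set $T\subseteq G$. Let $f$ have $\ell^q$-gradient, put $\lambda=\max_{t\in T}\|\nabla_tf\|_q$, and let $k\ge1$ be an integer with $2^k\ge N^{2q}|T|$. Then, for every $a$ in the unital algebra generated by the $e_i$,
\[
 \|\nabla_hf\|_{2q}\le(2k+1)\lambda\qquad\text{for all }h\in\supp a.
\]
\end{proposition}

\begin{proof}
Given $h\in\supp a$, choose $x$ such that the $(h,1)$-entry of $\pi_x(a)$ is non-zero. Apply Lemma~\ref{lem:paths} to the matrices $\pi_x(e_i)$. Every step is a left multiplication by an element of $T$. Since $\|\cdot\|_{2q}\le\|\cdot\|_q$, in the first case of the lemma we are done by \eqref{eq:subadd}.

In the second case write the paths as $g_l^\nu=t_l^\nu g_{l-1}^\nu$ with $t_l^\nu\in T$. For $z\in G$ put
\[
 \phi_l(z)=2^{-k}\sum_\nu\bigl(f(g_l^\nu z)-f(g_{l-1}^\nu z)\bigr)=2^{-k}\sum_\nu\nabla_{t_l^\nu}f(g_{l-1}^\nu z).
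\]
Telescoping along each path and averaging over $\nu$, we obtain
\[
 \nabla_hf(z)=2^{-k}\sum_\nu\bigl(f(hz)-f(g_m^\nu z)\bigr)+\sum_{l=1}^m\phi_l(z)+2^{-k}\sum_\nu\bigl(f(g_0^\nu z)-f(z)\bigr).
\]
By (ii) of Lemma~\ref{lem:paths} and \eqref{eq:subadd}, the first and the last term have $\ell^{2q}$-norm at most $k\lambda$ each.

Clearly, $\|\phi_l\|_q\le\lambda$. Moreover, for fixed $z$ the points $g_{l-1}^\nu z$ are distinct, so Jensen's inequality gives
\[
 |\phi_l(z)|^q\le2^{-k}\sum_\nu|\nabla_{t_l^\nu}f(g_{l-1}^\nu z)|^q\le2^{-k}\sum_{t\in T}\|\nabla_tf\|_q^q\le N^{-2q}\lambda^q.
\]
Therefore $\|\phi_l\|_{2q}^{2q}\le\|\phi_l\|_\infty^q\|\phi_l\|_q^q\le N^{-2q}\lambda^{2q}$, that is, $\|\phi_l\|_{2q}\le\lambda/N$. As $m\le N$, the middle term has norm at most $\lambda$.
\end{proof}

\section{Eigenvectors of a second diagonal}\label{sec:eigen}

In this section we fix the following data.
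\begin{itemize}
\item A system $\Theta$ with an invariant probability measure $\mu$ of full support.
\item An essential function $f$ for $\Theta$, with $S$, $\kappa$, $U$ as in Definition~\ref{def:E}.
\item A system $\Theta'$ whose crossed product $B$ is identified, as a $*$-algebra, with a corner $1_BA1_B$, where $1_B$ is a projection with $A1_BA=A$.
\end{itemize}
We omit $\pi_x$ from the notation, so that the operators below depend on $x$. Put $P_B=1_BP1_B$ and, for $h\in H$,
\[
 c_h=1_hP1_h-v_hPv_h^*=1_h[P,v_h]v_h^*\in\cS^q,
\]
where $1_h=v_hv_h^*\in D'$.

For a finite-dimensional unital subalgebra $C\subseteq D'$ define
\[
 E_C(T)=\sum_e eTe,
\]
where $e$ runs over the minimal projections of $C$. This is the average of $bTb$ over the elements $b=\sum_e\pm e$. In particular, $E_C$ is a contraction of $\cS^p$. If $C\subseteq C'$, then $E_CE_{C'}=E_{C'}E_C=E_{C'}$.

Choose $a_i\in A1_B$ and $b_i\in1_BA$ with $\sum_ia_ib_i=1$. The finitely many elements $b_iu_sa_j$, with $s\in S$, belong to $B$. Hence there are a finite symmetric set $F\subseteq H$ and a finite-dimensional unital subalgebra $C_*\subseteq D'$, containing $1_h$ for $h\in F$, such that they all lie in $\sum_{h\in F}C_*v_h$. We call a finite-dimensional subalgebra of $D'$ \emph{admissible} if it contains $C_*$. There are countably many admissible subalgebras, they are directed by inclusion, and their union is $D'$.

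\begin{lemma}\label{lem:lower}
There is $\kappa'>0$ with the following property. Let $x\in U$, and let $Q$ be an operator on $1_B\ell^2(G_x)$ which commutes with $C_*$ and satisfies $Q-P_B\in\cS^p$. Then
\[
 \sum_{h\in F}\|[Q,v_h]\|_p\ge\kappa'.
\]
\end{lemma}

\begin{proof}
Put $\widetilde Q=\sum_ia_iQb_i$. Then
\[
 \widetilde Q-P=\sum_ia_i(Q-P_B)b_i+\sum_i[a_i,P]b_i\in\cS^p,
\]
so the diagonal of $\widetilde Q$ is $f+t$ for some $t\in\ell^p(G_x)$. For $g,sg\in G_x$, the $(sg,g)$-entry of $[\widetilde Q,u_s]$ has modulus $|\nabla_s(f+t)(g)|$. These entries lie in distinct rows and columns, so their $\ell^p$-norm is at most $\|[\widetilde Q,u_s]\|_p$. Applying \eqref{eq:E} to the real part of $t$, we get
\[
 \sum_{s\in S}\|[\widetilde Q,u_s]\|_p\ge\kappa.
\]
On the other hand,
\[
 [\widetilde Q,u_s]=\sum_{i,j}a_i\,[Q,b_iu_sa_j]\,b_j,
\]
and $[Q,dv_h]=d[Q,v_h]$ for $d\in C_*$. Thus $\|[\widetilde Q,u_s]\|_p$ is at most a constant, independent of $x$ and $Q$, times $\sum_{h\in F}\|[Q,v_h]\|_p$.
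\end{proof}

We shall need the inequality
\[
 \|T+T'\|_p^2+\|T-T'\|_p^2\le2\|T\|_p^2+2(p-1)\|T'\|_p^2,\qquad T,T'\in\cS^p,\quad 2\le p<\infty,
\]
of Ball, Carlen and Lieb \cite{BCL}. If a linear contraction of $\cS^p$ fixes $T$ and annihilates $T'$, then $\|T-T'\|_p\ge\|T\|_p$. In that case we deduce that
\begin{equation}\label{eq:martingale}
 \|T+T'\|_p^2\le\|T\|_p^2+2(p-1)\|T'\|_p^2
\end{equation}
(see \cite{RX} for the sharp form).

\begin{lemma}\label{lem:average}
Let $C_0$ be admissible. There are finite-dimensional subalgebras $C_n^h\supseteq C_0$ of $D'$, for $n\ge1$ and $h\in F$, and operators $Q_L\in P_B+\cS^p$ on $1_B\ell^2(G_x)$, for $L\ge1$, which commute with $C_0$ and satisfy
\begin{equation}\label{eq:average}
 [Q_L,v_h]=\Bigl(\frac1L\sum_{n=1}^LE_{C_n^h}(c_h)+R_{L,h}\Bigr)v_h,\qquad \int\|R_{L,h}\|_p^2\,d\mu=O(L^{-1/5}).
\end{equation}
In particular, along a subsequence, $\|R_{L,h}\|_p\to0$ for all $h\in F$ and almost all $x$.
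\end{lemma}

\begin{proof}
Let $C_n\subseteq D'$ be generated by the projections $wew^*$, where $e$ is a minimal projection of $C_0$ and $w$ is a product of at most $n$ elements $v_h$ with $h\in F$. Conjugation by $v_h$ is multiplicative on $D'$, and conjugation by $v_h^*$ agrees on $D'$ with conjugation by $v_{h^{-1}}$. Hence both $v_hC_nv_h^*$ and $v_h^*C_nv_h$ lie in $C_{n+1}$. Put
\[
 C_n^h=v_hC_nv_h^*+(1_B-1_h)C_n.
\]
Then
\begin{equation}\label{eq:nested}
 C_{n-1}\subseteq C_n^h\subseteq C_{n+1}.
\end{equation}
Abbreviate $E_{C_n}$ and $E_{C_n^h}$ to $E_n$ and $E_n^h$.

We claim that
\begin{equation}\label{eq:growth}
 \Bigl(\int\|P_B-E_nP_B\|_p^p\,d\mu\Bigr)^{1/p}=O(n^{2/5}).
\end{equation}
Indeed, let $T\subseteq G$ be a finite symmetric set containing $1$, the supports of the $v_h$ with $h\in F$, and the supports of the minimal projections of $C_0$. The algebra $C_n$ is generated by at most $(|F|+1)^n\dim C_0$ commuting projections, all supported in $T^{2n+1}$. Apply Proposition~\ref{prop:poly} to them. We have $\lambda=O(n)$ by \eqref{eq:subadd}, and we can take $k=O(n)$. Thus $\|\nabla_gf\|_{2q}=O(n^2)$ for every $g$ in the support of an element of $C_n$. Now $P_B-E_nP_B$ is the average of the operators
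\[
 P_B-bPb=b\,[b,P]\,1_B,\qquad b=\sum_e\pm e\in C_n.
\]
Each $b$ is self-adjoint with $b^2=1_B$, so $\|b\|\le1$. Lemma~\ref{lem:schatten} now gives \eqref{eq:growth}.

Define $Q_L=\frac1L\sum_{n=1}^LE_nP_B$. This operator commutes with $C_0$, and in particular with $1_h$ and $1_{h^{-1}}$. Consequently,
\[
 [Q_L,v_h]=(1_hQ_L-v_hQ_Lv_h^*)v_h.
\]
Furthermore, $v_h(E_nP_B)v_h^*=E_n^h(v_hPv_h^*)$ and $1_hE_n^hP_B=E_n^h(1_hP1_h)$. This yields the formula in \eqref{eq:average}, with
\[
 R_{L,h}=\frac1L\,1_h\sum_{n=1}^Ld_n,\qquad d_n=(E_n-E_n^h)P_B.
\]

By \eqref{eq:nested} we have $d_n=(E_n-E_n^h)(P_B-E_{n+1}P_B)$. Since $p\geq 2$, it follows from \eqref{eq:growth} that $\int\|d_n\|_p^2\,d\mu=O(n^{4/5})$. Again by \eqref{eq:nested}, the contraction $E_{n+1}$ annihilates $d_n$ and fixes $d_m$ for $m\ge n+2$. We may therefore apply \eqref{eq:martingale} repeatedly to the terms of even index, and then to those of odd index. We obtain
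\[
 \Bigl\|\sum_{n=1}^Ld_n\Bigr\|_p^2\le4(p-1)\sum_{n=1}^L\|d_n\|_p^2.
\]
Integrating, we conclude that $\int\|R_{L,h}\|_p^2\,d\mu=O(L^{-2}\cdot L\cdot L^{4/5})=O(L^{-1/5})$.
\end{proof}

\begin{proposition}\label{prop:eigen}
For every $x\in U$, the algebra $D'$ has an eigenvector in $1_B\ell^2(G_x)$.
\end{proposition}

\begin{proof}
Let $C_0$ be admissible. Since $C_0\subseteq C_n^h$, we have $\|E_{C_n^h}(c_h)\|_p\le\|E_{C_0}(c_h)\|_p$. Thus Lemmas~\ref{lem:lower} and~\ref{lem:average} give
\begin{equation}\label{eq:key}
 \sum_{h\in F}\|E_{C_0}(c_h)\|_p\ge\kappa'
\end{equation}
for almost all $x\in U$. The left-hand side is continuous in $x$ by \eqref{eq:cont}, and $\mu$ has full support. Hence \eqref{eq:key} holds for all $x\in U$ and all admissible $C_0$.

Fix $x\in U$ and suppose that there is no eigenvector. Then the spectral measure on $Y$ of any $\xi\in1_B\ell^2(G_x)$ has no atoms. Therefore $\max_e\|e\xi\|\to0$ as $C_0$ increases, where $e$ runs over the minimal projections of $C_0$. For the rank one operator $T=\langle\cdot,\xi'\rangle\xi$ we get
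\[
 \|E_{C_0}(T)\|_p^p=\sum_e\|e\xi\|^p\|e\xi'\|^p\le\max_e\|e\xi\|^p\,\|\xi'\|^p\longrightarrow0.
\]
The operators of finite rank are dense in $\cS^p$, and the $E_{C_0}$ are contractions. So $E_{C_0}(c_h)\to0$ in $\cS^p$ for every $h$, which contradicts \eqref{eq:key}.
\end{proof}

The same two lemmas transfer the essential function from $G$ to $H$.

\begin{proposition}\label{prop:transfer}
If $\Theta$ is free, and $\Theta'$ is free and global, then $\Theta'$ has property (E).
\end{proposition}

\begin{proof}
Since there are only countably many admissible $C_0$, we can choose $x\in U$ at which the last assertion of Lemma~\ref{lem:average} holds for all of them. The representation $\pi_x$ is irreducible, and hence so is the representation of the corner $B$ on $1_B\ell^2(G_x)$. By Proposition~\ref{prop:eigen} and Lemma~\ref{lem:free}, the latter is an orbit representation of $\Theta'$. Thus it has an orthonormal basis $(\zeta_k)_{k\in H}$ of eigenvectors with distinct weights, such that $v_h\zeta_k\in\TT\zeta_{hk}$.

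Put $f'(k)=\langle P\zeta_k,\zeta_k\rangle$. This is a bounded real function on $H$, and
\[
 \nabla_hf'(k)=\langle c_h\zeta_{hk},\zeta_{hk}\rangle.
\]
As $c_h\in\cS^q$, the function $f'$ has $\ell^q$-gradient.

Let $\diag$ denote the diagonal part of an operator in this basis. Since $D'$ separates the weights, $E_{C_0}(T)\to\diag T$ in $\cS^p$ as $C_0$ increases. This is clear for matrix units, and follows for all $T\in\cS^p$ by density. Observe also that
\[
 \|E_{C_n^h}(c_h)-\diag c_h\|_p\le\|E_{C_0}(c_h)-\diag c_h\|_p.
\]

Regard a real $t\in\ell^p(H)$ as a diagonal operator, and apply Lemma~\ref{lem:lower} to $Q=Q_L+t$. The operator $\diag c_h+t-v_htv_h^*$ is diagonal, and its $\cS^p$-norm is $\|\nabla_h(f'+t)\|_p$. Using \eqref{eq:average} and letting $L\to\infty$ along the subsequence, we obtain
\[
 \kappa'\le\sum_{h\in F}\|\nabla_h(f'+t)\|_p+\sum_{h\in F}\|E_{C_0}(c_h)-\diag c_h\|_p.
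\]
The last sum tends to zero as $C_0$ increases. Hence $f'$ is essential for $\Theta'$, with the data $F$, $\kappa'$ and $Y$.
\end{proof}

\begin{example}
The invariant measure cannot be omitted from Proposition~\ref{prop:eigen}. The complex Leavitt algebra with generating isometries $s_1,\dots,s_n$, $n\ge2$, is the crossed product of the usual partial action of the free group of rank $n$ on $\{1,\dots,n\}^{\NN}$. The graphs $G_x$ are $(n+1)$-regular trees, so property (E) holds by Proposition~\ref{prop:examples}. Let $(w_{ij})$ be a unitary matrix whose entries have moduli at most $\rho<1$. The elements $s_i'=\sum_jw_{ji}s_j$ give a second crossed product decomposition of the same algebra. For a word $\alpha$ and a basis vector $\xi_g$ of any $\pi_x$, we have $\|(s'_\alpha)^*\xi_g\|\le\rho^{|\alpha|}$. Thus the second diagonal has no eigenvector in any $\pi_x$.
\end{example}

\section{Recovering the twisted groupoid}\label{sec:groupoid}

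In this section $\Theta$ and $\Theta'$ are free and minimal, and $\cA=M_\infty(A)=M_\infty(B)$ as $*$-algebras. We denote the two diagonals of $\cA$ by $\cD$ and $\cD'$, and their spectra by $\widetilde X=X\times\NN$ and $\widetilde Y=Y\times\NN$. We make the following assumption:
\begin{equation}\label{eq:hyp}
 \begin{gathered}
 \text{every orbit representation of $\cA$ for one of the two systems}\\
 \text{has an eigenvector for the diagonal of the other.}
 \end{gathered}
\end{equation}

By Lemma~\ref{lem:free}, the two systems then have the same orbit representations up to equivalence. Each of these representations has two orthonormal bases of eigenvectors, $(\xi_z)$ and $(\zeta_y)$, indexed by an orbit in $\widetilde X$ and an orbit in $\widetilde Y$. The basis vectors are unique up to phase. Put
\[
 m(z,y)=|\langle\xi_z,\zeta_y\rangle|^2
\]
if $z$ and $y$ belong to the same representation, and $m(z,y)=0$ otherwise. For a compact open set $e\subseteq\widetilde Y$ we have
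\[
 \omega_z(e)=\sum_{y\in e}m(z,y).
\]
Hence $m(z,y)=\inf_{e\ni y}\omega_z(e)$, and $m$ is upper semicontinuous on $\widetilde X\times\widetilde Y$. Notice also that $\sum_ym(z,y)=1$.

Since $\Theta'$ is free, we may regard $\widetilde\cH=\cH\times(\NN\times\NN)$ as an equivalence relation on $\widetilde Y$, keeping its \'etale topology. For a compact open set $W\subseteq\widetilde\cH$, let $W[y]$ be the finite set $\{y':(y',y)\in W\}$. Each $a\in\cA$ is \emph{carried} by some such $W$, in the sense that $a\zeta_y$ lies in the span of $\{\zeta_{y'}:y'\in W[y]\}$ for all $y$.

\begin{lemma}\label{lem:local}
Let $X_0\subseteq\widetilde X$ be compact and $0<\eps<1$. There is a compact open set $W\subseteq\widetilde\cH$ such that, for every $z\in X_0$, some $y\in\widetilde Y$ satisfies
\begin{equation}\label{eq:local}
 \sum_{y'\in W[y]}m(z,y')\ge1-\eps.
\end{equation}
\end{lemma}

\begin{proof}
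Let $Z_W$ be the set of those $z\in\widetilde X$ for which \eqref{eq:local} holds with some $y$. Write $W$ as a finite disjoint union of compact open bisections. We see that the sum in \eqref{eq:local} is upper semicontinuous in $(z,y)$, and that it vanishes unless $y$ lies in the compact source of $W$. Thus $Z_W$ is closed.

The countably many sets $Z_W$ cover $\widetilde X$. Indeed, the numbers $m(z,y')$ sum to $1$ over a single orbit. By the Baire category theorem, some $Z_W$ contains a non-empty open set $O$.

By minimality and compactness, there are finitely many partial isometries $u_i\in\cA$ normalizing $\cD$, whose source projections are compact open subsets of $O$ and whose range projections cover $X_0$. Let $W'$ carry all of them. For $z\in X_0$ we can write $\xi_z=u_i\xi_{z'}$, up to phase, with $z'\in O$. For a suitable $y$, the vector $\xi_{z'}$ is within distance $\sqrt\eps$ of the span of the $\zeta_{y'}$ with $y'\in W[y]$. Since $\|u_i\|\le1$, the vector $\xi_z$ is within distance $\sqrt\eps$ of the span of the $\zeta_{y'}$ with $y'\in(W'W)[y]$. So $W'W$ has the required property.
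\end{proof}

\begin{lemma}\label{lem:atom}
Let $m_0=m(z_0,y_0)>0$, let $0<\eps<m_0$, and let $V$ be a neighbourhood of $y_0$. There are a compact open set $e$ with $y_0\in e\subseteq V$ and an open neighbourhood $O$ of $z_0$ such that, for each $z\in O$, some $y\in e$ satisfies
\[
 m_0-\eps\le m(z,y)\le\omega_z(e)\le m_0+\eps.
\]
\end{lemma}

\begin{proof}
Take $W$ as in Lemma~\ref{lem:local} for a compact neighbourhood $X_0$ of $z_0$. The complement of the unit space in $WW^{-1}$ is compact, and its image in $\widetilde Y\times\widetilde Y$ misses the diagonal. Hence any sufficiently small compact open neighbourhood $e$ of $y_0$ meets each set $W[y]$ in at most one point. Choose such an $e\subseteq V$ with $\omega_{z_0}(e)\le m_0+\eps$. Let $O\subseteq X_0$ be an open neighbourhood of $z_0$ on which $\omega_z(e)$ is constant.

For $z\in O$, the total mass of $m(z,\cdot)$ on $e$ lies between $m_0$ and $m_0+\eps$. By \eqref{eq:local}, all but at most $\eps$ of it is concentrated at a single point.
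\end{proof}

\begin{theorem}\label{thm:reconstruct}
Under the assumption \eqref{eq:hyp}, the systems $\Theta$ and $\Theta'$ are Kakutani equivalent.
\end{theorem}

\begin{proof}
Choose $z_0\in X\times\{1\}$ and $y_0\in\widetilde Y$ with $m_0=m(z_0,y_0)>0$. Let $e_0$ and $O_0$ be given by Lemma~\ref{lem:atom} for $\eps=m_0/4$. For each $z\in O_0$ we get a point $\psi(z)\in e_0$ with $m(z,\psi(z))\ge3m_0/4$. The other points of $e_0$ have total mass at most $m_0/2$. Thus
\begin{equation}\label{eq:unique}
 \psi(z)\text{ is the only point $y\in e_0$ with }m(z,y)>m_0/2.
\end{equation}

Let $z_1\in O_0$, and apply Lemma~\ref{lem:atom} to $(z_1,\psi(z_1))$ with arbitrary $V\subseteq e_0$ and $\eps<m_0/4$. By \eqref{eq:unique}, the point it provides for $z$ near $z_1$ is $\psi(z)$. It follows that $\psi$ and $z\mapsto m(z,\psi(z))$ are continuous at $z_1$. It also follows that there is a fixed projection $e\in\cD'$ such that
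\begin{equation}\label{eq:approx}
 \|e\xi_z-\Pi_z\xi_z\|^2=\omega_z(e)-m(z,\psi(z))\le2\eps\qquad\text{for all $z$ near $z_1$},
\end{equation}
where $\Pi_z$ is the orthogonal projection onto $\CC\zeta_{\psi(z)}$.

The hypotheses are symmetric in the two systems. So we also have a continuous map $\chi$ from a neighbourhood of $y_0$ to $\widetilde X$, with $\chi(y_0)=z_0$ and $m(\chi(y),y)\ge3m_0/4$. By \eqref{eq:unique}, $\psi\chi(y)=y$ for $y$ near $y_0$. Symmetrically, $\chi\psi(z)=z$ for $z$ near $z_0$. Therefore $\psi$ restricts to a homeomorphism, with inverse $\chi$, between non-empty compact open sets $O\subseteq X\times\{1\}$ and $K\subseteq Y\times\{j\}$, for some $j$. We identify them with clopen subsets of $X$ and $Y$. They meet all orbits, by minimality.

It remains to compare the twists. We can identify $\Sigma|_O$ with the set of pairs $(\xi',\xi)$ of unit eigenvectors for $\cD$, with weights in $O$ and lying in the same orbit representation, taken up to a common phase. The identification is
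\[
 (\lambda,g,x)\longmapsto(\lambda\pi_x(u_g)\xi_1,\xi_1),
\]
and the product becomes $(\xi'',\xi')(\xi',\xi)=(\xi'',\xi)$. The functional $a\mapsto\langle a\xi,\xi'\rangle$ attached to $(\lambda,g,x)$ is given on $A$ by $a\mapsto\overline\lambda\,a_g(gx)$. Hence the topology of $\Sigma|_O$ is that of pointwise convergence of these functionals on $\cA$. The same description applies to $\Sigma'|_K$.

For a unit eigenvector $\xi$ of weight $z\in O$, put $\widehat\xi=\Pi_z\xi/\|\Pi_z\xi\|$. This is a unit eigenvector for $\cD'$ of weight $\psi(z)$, and $\langle\widehat\xi,\xi\rangle>0$. The map
\[
 \Phi:\Sigma|_O\to\Sigma'|_K,\qquad(\xi',\xi)\mapsto(\widehat{\xi'},\widehat\xi),
\]
is a $\TT$-equivariant homomorphism of groupoids. The analogous map defined by $\chi$ is its inverse.

To see that $\Phi$ is continuous, let $a\in\cA$. For $\xi$ and $\xi'$ of weights $z$ and $z'$ we have
\[
 \langle a\widehat\xi,\widehat{\xi'}\rangle=\frac{\langle a\Pi_z\xi,\Pi_{z'}\xi'\rangle}{\sqrt{m(z,\psi(z))\,m(z',\psi(z'))}}.
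\]
The denominator is continuous and non-zero. By \eqref{eq:approx}, near any given point of $\Sigma|_O$ the numerator is within $2\sqrt{2\eps}\,\|a\|$ of a continuous function $\langle e'ae\,\xi,\xi'\rangle$, with fixed $e,e'\in\cD'$. Since $\eps$ is arbitrarily small, the numerator is continuous as well. By symmetry, $\Phi^{-1}$ is continuous. Passing to the quotients by $\TT$, we obtain the desired isomorphism $\cG|_O\to\cH|_K$.
\end{proof}

\section{Rigidity of crossed products}\label{sec:main}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $\Theta$ be a free minimal twisted partial system which has property (E) and an invariant probability measure. Let $\Theta'$ be a free twisted partial system which is global or has property (E). Let $A$ and $B$ be their crossed products. If $M_\infty(A)\cong M_\infty(B)$ as complex $*$-algebras, then $\Theta$ and $\Theta'$ are Kakutani equivalent.
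\end{theorem}

\begin{proof}
Identify both stabilizations with one $*$-algebra $\cA$, and regard $A$ and $B$ as the upper left corners for the two systems of matrix units. By Lemma~\ref{lem:free}, the algebra $A$ is simple. Hence so are $\cA$ and $B$, and $\Theta'$ is minimal.

Let $\mu$ be the invariant measure of $\Theta$. The functional $a\mapsto\int a_1\,d\mu$ is a positive trace on $A$, by the invariance of $\mu$ and the equality $\sigma_{g,g^{-1}}=\sigma_{g^{-1},g}\circ\theta_{g^{-1}}$. It is faithful, since $\mu$ has full support. Extend it to $\cA$ by summing over the diagonal entries, and restrict the extension to $D'$. We obtain a non-zero finite measure on $Y$, which is invariant by the trace property. Thus $\Theta'$ also has an invariant probability measure, and this measure has full support.

For some $n$, the algebra $B$ is a corner of the simple algebra $M_n(A)$. Observe that $M_n(A)$ is the crossed product of the product of $\Theta$ with the translation action of $\ZZ/n\ZZ$ on itself. This product system is free and has an invariant probability measure of full support. If $f$ is essential for $\Theta$, with the data $S$, $\kappa$, $U$, then $(g,i)\mapsto f(g)$ is essential for the product system, with the data $S\times\{0\}$, $\kappa$, $U\times\ZZ/n\ZZ$.

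So the results of Section~\ref{sec:eigen} apply. Every orbit meets $U$, and points of one orbit give equivalent representations. Therefore Proposition~\ref{prop:eigen} shows that every orbit representation of $\cA$ for $\Theta$ has an eigenvector for the diagonal of $M_\infty(B)$.

The system $\Theta'$ has property (E), either by assumption or by Proposition~\ref{prop:transfer}. Hence we may repeat the argument with the roles of $\Theta$ and $\Theta'$ exchanged. This proves \eqref{eq:hyp}, and Theorem~\ref{thm:reconstruct} completes the proof.
\end{proof}

In particular, Theorem~\ref{thm:main} applies to the partial actions of free groups in Proposition~\ref{prop:examples}(ii), whenever they are free and minimal and preserve a probability measure. For global actions we obtain the theorem stated in the Introduction.

\begin{corollary}\label{cor:global}
Let $G$ be a finitely generated non-amenable group with $H^1(G,\ell^qG)\ne0$. Let $\Theta$ be a free minimal global system over $G$ with an invariant probability measure, and let $\Theta'$ be a free global system over any countable group $H$.
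\begin{enumerate}[(i)]
\item If $M_\infty(A)\cong M_\infty(B)$ as complex $*$-algebras, then $\Theta$ and $\Theta'$ are Kakutani equivalent, and $H$ is finitely generated and quasi-isometric to $G$.
\item If both twists are trivial, then such an isomorphism exists if and only if the groupoids $\cG$ and $\cH$ are Kakutani equivalent.
\end{enumerate}
\end{corollary}

\begin{proof}
The Kakutani equivalence in (i) follows from Proposition~\ref{prop:examples} and Theorem~\ref{thm:main}. By \cite[Section 2]{Li2}, countable groups with Kakutani equivalent free actions on totally disconnected compact spaces are coarsely equivalent. A group coarsely equivalent to a finitely generated group is finitely generated and quasi-isometric to it.

For the converse in (ii) we use \cite[Theorem 3.2]{CRS}. It says that ample groupoids with $\sigma$-compact unit spaces are Kakutani equivalent if and only if their products with $\NN\times\NN$ are isomorphic. Such an isomorphism induces a $*$-isomorphism $M_\infty(A)\to M_\infty(B)$.
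\end{proof}

For odometers the algebra determines even the group and the action, up to finite index. The passage from orbit equivalence to conjugacy in the next proof follows the idea of \cite{CM}.

\begin{corollary}\label{cor:odometer}
In Corollary~\ref{cor:global}(i), suppose that $X=\varprojlim G/G_n$, where $(G_n)$ is a decreasing sequence of normal subgroups of finite index with trivial intersection, and that $G$ acts by translations. Then there are an index $m$, an isomorphism $\rho$ of $G_m$ onto a subgroup of finite index in $H$, and clopen sets $O'\subseteq X$ and $K'\subseteq Y$ with the following properties. The two actions are induced from the actions of $G_m$ on $O'$ and of $\rho(G_m)$ on $K'$, and the latter two actions are conjugate via $\rho$.
\end{corollary}

\begin{proof}
Let $\psi:O\to K$ come from a Kakutani equivalence. Shrinking $O$, we may assume that it is a coset of the closure $\overline{G_n}$ for some $n$. Then
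\[
 \psi(gx)=c(g,x)\psi(x),\qquad g\in G_n,\ x\in O,
\]
for a continuous cocycle $c:G_n\times O\to H$. Choose $m\ge n$ such that $c(s,\cdot)$ is constant on the cosets of $\overline{G_m}$ for all $s$ in a finite symmetric generating set of $G_n$. Since $G_n$ permutes these cosets, the same is true for all $c(g,\cdot)$.

Fix one such coset $O'\subseteq O$, and put $K'=\psi(O')$. The restriction of $c$ to $G_m\times O'$ is given by a homomorphism $\rho:G_m\to H$, which is injective by freeness. If $hK'$ meets $K'$, then $h\psi(x)=\psi(gx)$ for some $x\in O'$ and $g\in G_m$, whence $h=\rho(g)$. So the translates of $K'$ are pairwise disjoint and indexed by $H/\rho(G_m)$. They cover $Y$ by minimality, and there are finitely many of them by compactness.
\end{proof}

\begin{example}
Let $G$ be a non-abelian free group of finite rank, or the fundamental group of a closed hyperbolic surface, acting on a free odometer $X$. Suppose that the crossed product of a free action of a countable group $H$ on a Cantor set is stably $*$-isomorphic to $\LC(X)\rtimes G$. Then $H$ is abstractly commensurable with $G$, and its action is virtually conjugate to the odometer. In particular, although the groups in these two families are measure equivalent, their crossed products of this kind are never stably $*$-isomorphic.
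\end{example}

\end{document}
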